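\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\sH}{\mathsf H}
\newcommand{\st}{\mathsf t}
\newcommand{\tX}{\widetilde X}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fu}{\mathfrak u}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\MD}{M_{\mathrm{Dol}}}
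\newcommand{\MB}{M_{\mathrm B}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{The $P=W$ identity for moduli spaces of elliptic difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $P=W$ theorem for linear difference equations of any rank on an elliptic curve, with generic torsion singularities. Under the elliptic Riemann--Hilbert correspondence, the perverse filtration of the Dolbeault moduli space becomes the limit weight filtration of the Betti moduli space. The proof rests on an action of $\fsl_4$ on the whole, impure, cohomology of moduli spaces of one-dimensional sheaves on the complement of a smooth anticanonical curve. As an application, the perversity and the two Hodge degrees play symmetric roles in this cohomology.
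\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The perverse filtration of a Lagrangian fibration is known to agree with a weight filtration in several settings. For Higgs bundles on a curve this is the $P=W$ conjecture of de Cataldo--Hausel--Migliorini \cite{dCHM}, proved by Maulik--Shen \cite{MS}, Hausel--Mellit--Minets--Schiffmann \cite{HMMS} and Maulik--Shen--Yin \cite{MSY1}. Su \cite{Su} treats tame parabolic Higgs bundles for all reductive groups. For projective hyper-K\"ahler manifolds, Shen--Yin \cite{SY} identify perverse numbers with Hodge numbers, and Harder--Li--Shen--Yin \cite{HLSY} identify the perverse filtration with the limit weight filtration of a degeneration.

The three proofs for $\mathrm{GL}_n$ start from Markman's theorem that tautological classes generate the cohomology \cite{Ma}. With the wild $P=W$ conjecture in view, Lee--Lee \cite{LL} extended this theorem to the pure part of the cohomology for irregular Higgs bundles. They regard these as one-dimensional sheaves on the complement of a non-reduced anticanonical divisor in a projective surface.

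Other anticanonical divisors correspond to difference equations in place of connections. This paper treats the least degenerate case, in which the divisor is smooth and the equations are elliptic difference equations \cite{Ra}. Two things change. The Dolbeault cohomology is never pure, because the symplectic form has weight three, so Markman's argument sees only a part of it. The Betti cohomology is not of Hodge--Tate type, because the monodromy of an elliptic difference equation is another elliptic difference equation \cite{Kr,Ra}. We show that $P=W$ nevertheless holds on all of the cohomology, with the weight filtration taken in the limit as the step of the equation tends to zero. We know of no earlier $P=W$ theorem for these spaces.

\subsection{Main results}
Fix a rank $r\ge1$, integers $m_1,\dots,m_l$, and vectors $a_1,\dots,a_l\in\Q^3$ which are distinct modulo $\Z^3$, such that
\begin{equation}\label{data}
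0<|m_i|\le r,\qquad \sum m_i=0,\qquad \sum m_ia_i=0 .
\end{equation}
For $\operatorname{Im}\tau>0$ and $\eta\in\C$, let $M(\tau,\eta)$ be the moduli space of stable degree zero difference equations
\[
\psi(z+\eta)=A(z)\psi(z)
\]
on rank $r$ bundles over $E_\tau=\C/(\Z+\Z\tau)$. Here $A$ has a simple zero or pole in $|m_i|$ directions, according to the sign of $m_i$, at the point $(1,\tau,\eta)\cdot a_i$ taken modulo $\eta$. Precise definitions are in Section \ref{sec:diff}.

The Dolbeault space $\MD=M(\tau,0)$ parametrizes multiplicative Higgs bundles. It is an elliptic Sklyanin integrable system \cite{HM}, and its Hitchin map defines a perverse filtration $P$. For $\operatorname{Im}\eta>0$, the Riemann--Hilbert correspondence identifies $M(\tau,\eta)$ analytically with a moduli space $\MB(\tau,\eta)$ of difference equations on $E_\eta$ with step $-\tau$. The curve $E_\eta$ degenerates as $\eta\to0$. Let $W^{\lim}$ be the limit weight filtration on $H^*(\MB)$ at this cusp.

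\begin{theorem}[Proposition \ref{bundle} and Theorem \ref{PW}]\label{introPW}
Suppose that the data \eqref{data} are generic in the sense of Definition \ref{generic}. The spaces $M(\tau,\eta)$ form a topological fiber bundle, which identifies $H^*(\MD,\Q)$ with $H^*(\MB,\Q)$. For all $j$ and $k$,
\[
P_kH^j(\MD,\Q)=W^{\lim}_{2k}H^j(\MB,\Q)=W^{\lim}_{2k+1}H^j(\MB,\Q).
\]
Moreover $\dim\Gr^P_kH^j(\MD)=\dim\Gr_F^kH^j(\MB)$.
\end{theorem}

The main step is a theorem on the Dolbeault side, which holds for more general surfaces. Let $D\neq\emptyset$ be a smooth anticanonical divisor on a smooth projective surface $Y$, and let $S=Y\setminus D$. Let $\mathcal L$ be a line bundle on $Y$, and let $B\subset|\mathcal L|$ be the open set of curves contained in $S$. We assume:
\begin{itemize}
\item[(G)] $c_1(\mathcal L)$ is primitive, $B\ne\emptyset$, and every curve in $B$ is integral, of arithmetic genus $n\ge1$.
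\end{itemize}
Let $f:M\to B$ be the relative compactified Jacobian. It is a Lagrangian fibration, with $\dim M=2n$. The spaces $\MD$ above are examples. Another is the family of compactified Jacobians of the plane curves of degree $d\ge3$ that cut out a fixed general divisor on a smooth cubic.

\begin{theorem}[Theorem \ref{sl4}]\label{introsl4}
Assume {\rm(G)}. There is a multiplicative decomposition
\[
H^j(M,\C)=\bigoplus_{p,q,k}H^j_{p,q,k}
\]
in which $(p,q)$ is Deligne's bigrading and $k$ splits the perverse filtration. Cup products with the symplectic class, its conjugate and a relative theta class extend to an action of $\fsl_4$ on $H^*(M,\C)$. A Cartan subalgebra is spanned by $p-n$, $q-n$ and $k-n$.
\end{theorem}

\begin{cor}[Corollary \ref{symmetry}]
The number $\dim H^j_{p,q,k}$ is symmetric in $p,q,k$. In particular, the perverse numbers of $M$ equal its Hodge numbers.
\end{cor}

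For instance, if $M$ is the complement of a smooth fiber in a general rational elliptic surface, then $H^*(M)$ is the standard representation of $\fsl_4$ plus eight trivial ones. In Corollary \ref{generators} we also extend tautological generation for $\MD$ beyond the pure part.

The proof has three steps.
\begin{enumerate}
\item We construct a normal crossing compactification of $M$ on which the symplectic form is log symplectic. The construction is modeled on complete collineations and on the complete complexes of Kapranov--Routis \cite{KR}. It gives a Lefschetz theorem for the symplectic class, as in Harder's work \cite{Ha}.
\item We combine this with the multiplicative decomposition theorem from the recent preprint of Maulik--Shen--Yin \cite{MSY2} to obtain $\fsl_4$. The closest earlier result is the action of $\fsl_4$ for compact Lagrangian fibrations, which comes from the Looijenga--Lunts--Verbitsky algebra; see \cite{SY,Sc}. There the symplectic class has weight two, and the representation is of a different shape.
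\item A congruence subgroup of $\SL_3(\Z)$ acts on the two periods and the step, as it does for the elliptic gamma function \cite{FHRZ}. We show that its action on cohomology integrates a subalgebra $\fsl_3\subset\fsl_4$, which lets us compare the Dolbeault and Betti sides. Our use of dense orbits follows an idea of Verbitsky \cite{Vb}.
\end{enumerate}
The rationality of the $a_i$ is needed in the third step, and we do not prove Theorem \ref{introPW} without it. We compare the two sides by parallel transport in $\eta$ and make no use of harmonic metrics.

\subsection{Outline}
Section 2 introduces the moduli spaces, the compactification and the spectral correspondence. The local analysis of the compactification is deferred to Appendix \ref{app}. Section 3 constructs the action of $\fsl_4$, identifies the monodromy and proves Theorem \ref{introPW}.

\subsection{Notations}
We work over $\C$, and cohomology has complex coefficients unless stated otherwise.
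\begin{itemize}
\item $I^{p,q}$ is Deligne's bigrading of a mixed Hodge structure. It splits $F$ and $W$, and it is compatible with morphisms and tensor products.
\item A grading operator \emph{splits} an increasing filtration $G$ if $G_k$ is the sum of its eigenspaces with eigenvalue at most $k$. An operator \emph{lowers} $G$ if it maps each $G_k$ into $G_{k-1}$.
\item $F|_D$ is the derived restriction of a sheaf $F$ to $D$.
\item $v_1,v_2,v_3$ is the standard basis of $\Z^3$, and $\nu_1,\nu_2,\nu_3$ is the dual basis.
\end{itemize}

\section{Moduli spaces}

\subsection{Sheaves on the holomorphic symplectic surface}
Let $(Y,D,\mathcal L)$ satisfy (G). Fix an isomorphism $K_Y\cong\cO(-D)$, that is, a symplectic form $\sigma_S$ on $S$ with a simple pole along $D$. The components of $D$ have genus one, and $Y$ is birationally ruled. If $Y$ is rational, then $D$ is connected because $H^1(K_Y)=0$. Otherwise every component of $D$ dominates the base of the ruling, so this base has genus one and $D$ has at most two components. In both cases $h^{1,0}(Y)\le1$, the map $H^1(\cO_Y)\to H^1(\cO_D)$ is injective, and $NS(Y)=H^2(Y,\Z)$ is unimodular.

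Since $c_1(\mathcal L)$ is primitive, some line bundle on $Y$ has degree one on the curves in $B$. Hence the relative compactified Jacobians of all degrees are isomorphic. Let $X$ be the moduli space of stable one-dimensional sheaves on $Y$ with determinant $\mathcal L$ and $\chi=1$, for any polarization. It is projective and carries a universal sheaf $\FF$ \cite[Chapter 4]{HL}. We identify $M$ with the open subset of $X$ where $F|_D=0$.

\begin{lem}\label{basic}
The variety $M$ is smooth, irreducible and symplectic of dimension $2n$, and $f$ is Lagrangian. The base $B$ is $\C^n$ or $\C^*\times\C^{n-1}$, and its general member is smooth. Sending a general $F$ to the zero divisor of its unique section defines a birational map $M\dashrightarrow\Sym^nS$.
\end{lem}

\begin{proof}
Smoothness is a special case of Lemma \ref{smoothmap}. A deformation of $F\in M$ has determinant trivial on $D$, hence equal to $\mathcal L$. So $T_FM=\Ext^1(F,F)$, which has dimension $\mathcal L^2+2=2n$. Since $F\otimes K_Y=F$, the trace of the Yoneda product is a nondegenerate form on this space. This is Mukai's symplectic form \cite[Chapter 10]{HL}.

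The fibers of $f$ are irreducible of dimension $n$, so $M$ is irreducible and $\dim B=n$. Each component of $D$ removes one hyperplane from $|\mathcal L|$, which gives the description of $B$. For $C\in B$ we have $\mathcal L|_C=\omega_C$. By a dimension count, $|\mathcal L|$ cuts out the complete canonical system on $C$. Thus $|\mathcal L|$ has no base points and its general member is smooth. For smooth $C$, Mukai's form vanishes on $H^1(\cO_C)$ because $H^2(\cO_C)=0$.

Finally, $n$ general points of $C$ impose independent conditions on $H^0(\omega_C)$, so they lie on no other member of $|\mathcal L|$. The map to $\Sym^nS$ is therefore generically injective, and the dimensions agree.
\end{proof}

\subsection{A log symplectic compactification}
Let $\cO_D(1)$ be sufficiently ample, and let $p:X\times D\to X$ be the projection. The complex $Rp_*(\FF|_D(1))$ has Tor-amplitude in $[-1,0]$. So the formation of $\mathcal G=R^0p_*(\FF|_D(1))$ commutes with base change. Let $\tX$ be the closure of $M$ in the blow-up of $X$ along the product of the Fitting ideals of $\mathcal G$, and put $\partial=\tX\setminus M$.

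\begin{prop}\label{resolution}
The projective variety $\tX$ is smooth, and $\partial$ is a normal crossing divisor. Over the local ring of $\tX$ at a generic point of $\partial$, the complex $\FF|_D$ is a sheaf annihilated by the maximal ideal.
\end{prop}

\begin{proof}
See Appendix \ref{app}.
\end{proof}

\begin{theorem}\label{logsymp}
Mukai's form extends to a nondegenerate section of $\Omega^2_{\tX}(\log\partial)$. In particular $K_{\tX}+\partial$ is trivial.
\end{theorem}

\begin{proof}
It suffices to check this in codimension one. Let $R$ be the local ring at a generic point of $\partial$, with uniformizer $t$, residue field $\Bbbk$ and fraction field $K$. Let $F$ be the pullback of $\FF$ to $Y_R$. We have an exact sequence
\begin{equation}\label{FQ}
0\to F(-D)\to F\to Q\to0,
\end{equation}
where $Q$ is a nonzero sheaf on $D_\Bbbk$. We will describe the logarithmic tangent space as a lattice halfway between two dual lattices.

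Since $F_\Bbbk$ is simple, $T_+=\Ext^1(F,F)$ is torsion free. It is thus a lattice in $\Ext^1(F_K,F_K)=\operatorname{Der}_\C(K)$. By Serre duality over $R$, the trace identifies $\Ext^2(F,F(-D))$ with $R$, and the image $T_-$ of $\Ext^1(F,F(-D))$ in $T_+$ is the dual lattice of $T_+$ for Mukai's form. Apply $\Hom(F,-)$ to \eqref{FQ}. Since $\Ext^2(F,F(-D))$ has no torsion, restriction to $D$ gives
\[
T_+/T_-\cong\Ext^1(F,Q)=\Ext^1_{D_R}(Q,Q).
\]
As $D_\Bbbk$ is a smooth curve, there is an exact sequence
\[
0\to\Ext^1_{D_\Bbbk}(Q,Q)\to\Ext^1_{D_R}(Q,Q)\to\Hom_{D_\Bbbk}(Q,Q)\to0 .
\]
Its outer terms have the same length, because $\omega_D$ is trivial. Let $T_0\subset T_+$ be the preimage of the first term. Then $T_+/T_0$ and $T_0/T_-$ have the same length.

For $x,y\in T_0$, the restriction of $x\circ y\in\Ext^2(F,F)$ to $D_R$ comes from $\Ext^2_{D_\Bbbk}(Q,Q)=0$. So $x\circ y$ lifts to $\Ext^2(F,F(-D))$, and its trace lies in $R$. Thus $T_0$ is contained in its dual lattice. By the equality of lengths, $T_0$ is self-dual.

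It remains to show that $T_0$ consists of the derivations of $R$ which preserve $(t)$. An element $x\in T_+$ defines a map $\Spec R[\epsilon]\to X$ and, by restriction to $D$, a self-extension $Q_x$ of $Q$. It lies in $T_0$ exactly when $tQ_x=0$.

If $x$ is a derivation of $R$, then $Q_x$ is the pullback of $Q$ along $\mathrm{id}+\epsilon x$. It is killed by $t+\epsilon x(t)$. Since $\epsilon Q_x\cong Q\ne0$, we get $x\in T_0$ if and only if $x(t)\in(t)$.

Conversely, let $x\in T_0$. Since $H^1(Q(1))=0$, the pullback $H^0(Q_x(1))$ of $\mathcal G$ is a free module over $R[\epsilon]/(t)$. Its Fitting ideals over $R[\epsilon]$ are powers of $(t)$, so $\Spec R[\epsilon]\to X$ lifts to the blow-up. The lift lands in $\tX$, because the schematically dense subscheme $\Spec K[\epsilon]$ maps to $M$. Hence $x$ is a derivation of $R$.
\end{proof}

\subsection{Elliptic difference equations}\label{sec:diff}
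We use the mini-holomorphic bundles of Charbonneau--Hurtubise \cite{CH} and Mochizuki \cite{Mo}, in which the periods and the step appear symmetrically. Fix the data \eqref{data}. Put $\TT=\R^3/\Z^3$ and $\TT^\circ=\TT\setminus\{a_1,\dots,a_l\}$. Let
\[
\Omega=\{\lambda:\R^3\to\C\text{ surjective and $\R$-linear}\}/\C^*=\C\PP^2\setminus\R\PP^2 .
\]
The orientations of $\R^3$ and $\C$ orient the line $\ker\lambda$, which defines an oriented foliation of $\TT$. Let $\cO_\lambda$ be the sheaf of functions on $\TT$ which are locally holomorphic functions of $\lambda$.

Let $V$ be a locally free $\cO_\lambda$-module on $\TT^\circ$. Restrict it to small transverse discs just before and just after $a_i$. This gives holomorphic bundles $V^-$ and $V^+$ on a disc with coordinate $z=\lambda-\lambda(a_i)$. Transport along the leaves identifies them away from $z=0$.

\begin{definition}
We call $V$ a \emph{$\lambda$-bundle} of type $(r,m)$ if it has rank $r$ and, at each $a_i$,
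\[
zV^+\subset V^-\subset V^+\ \text{ if }m_i\ge0,\qquad zV^-\subset V^+\subset V^-\ \text{ if }m_i\le0,
\]
where the last inclusion in each case has colength $|m_i|$.
\end{definition}

Families over an analytic space $A\to\Omega$ are defined in the same way, using functions pulled back from $A\times\C$. A nonzero proper subbundle of $V$ is a $\lambda$-bundle of a type $(r',m')$ with
\begin{equation}\label{subtype}
0<r'<r,\quad m_i'\text{ between $0$ and }m_i,\quad |m'_i|\le r',\quad|m_i-m'_i|\le r-r',\quad\textstyle\sum m_i'=0 .
\end{equation}

For a linear form $\ell$ on $\R^3$, put $\alpha_\ell=d\ell-\sum_id\big(\chi_i\,\ell(x-a_i)\big)$, where $\chi_i$ is a cutoff function equal to $1$ near $a_i$. This is a closed form with compact support on $\TT^\circ$. Define $d(V)\in\R^3$ by
\[
\ell(d(V))=\int_{\TT^\circ}c_1(V)\wedge\alpha_\ell .
\]
The class $c_1(V)$ is Poincar\'e dual to an integral $1$-chain with boundary $-\sum m_i[a_i]$, and $d(V)$ is its total displacement. Therefore
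\begin{equation}\label{degmod}
d(V)\equiv-\textstyle\sum m_ia_i\pmod{\Z^3}.
\end{equation}

\begin{lem}\label{degree}
For a $\lambda$-bundle of any type, $d(V)\in\ker\lambda$.
\end{lem}

\begin{proof}
Choose a connection on $\det V$ whose connection forms in $\cO_\lambda$-frames are multiples of $d\lambda$. Its curvature $\Theta$ satisfies $\Theta\wedge d\lambda=0$. Near $a_i$, the bundle $\det V$ is glued from two trivial bundles by $z^{m_i}$. So we may take $\chi_i$, and $\Theta$ near the support of $\chi_i$, invariant under rotation of $z$. Then $\int\Theta\wedge d(\chi_iz)=0$, and hence $\int\Theta\wedge\alpha_\lambda=0$.
\end{proof}

We call $V$ \emph{stable of degree zero} if $d(V)=0$ and $d(V')$ is negative in the oriented line $\ker\lambda$ for every nonzero proper subbundle $V'$. Let $\cM_\lambda$ be the moduli space of these objects of type $(r,m)$.

The space $\cM_\lambda$ has many algebraic structures. Choose $N\ge3$ with $Na_i\in\Z^3$ for all $i$, and let $\Gamma\subset\SL_3(\Z)$ be the principal congruence subgroup of level $N$. It fixes each $a_i\in\TT$. For a primitive covector $\nu:\Z^3\to\Z$, let $\Gamma_\nu$ be its stabilizer in $\Gamma$, and let
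\[
\Omega_\nu=\{\lambda:\nu\text{ is positive on }\ker\lambda\}\cong\{\operatorname{Im}\tau>0\}\times\C .
\]
For $\lambda\in\Omega_\nu$, put $E=\C/\lambda(\Z^3\cap\ker\nu)$ and $\eta=\lambda(v)$, where $v\in\Z^3$ satisfies $\nu(v)=1$. The map $\lambda$ identifies each slice $\nu=s$ with $E$. Restriction of $V$ gives bundles $V_s$ on $E$. They are constant in $s$, except for a Hecke modification of length $|m_i|$ whenever the slice crosses $a_i$. Translation by $v$ identifies $V_s$ with the translate of $V_{s+1}$ by $\eta$. Thus $V$ defines a difference equation on $V_s$ with step $\eta$. Conversely, the chain of modifications and the final isomorphism determine $V$, also in families. We have
\begin{equation}\label{slices}
\nu(d(V))=\int_0^1\deg V_s\,ds ,
\end{equation}
so by Lemma \ref{degree} our stability is the usual stability of parabolic difference modules \cite{Mo}.

The quotient $\Omega_\nu/\Gamma_\nu$ is the universal elliptic curve of level $N$, with fiber coordinate $\eta/N$, and the points $\lambda(a_i)$ depend algebraically on it. So the chains just described form an algebraic stack over $\Omega_\nu/\Gamma_\nu$. The stable ones are bounded. Indeed, a step of the Harder--Narasimhan filtration of $V_s$ at which the slope drops by more than $l$ is preserved by the equation, and stability then bounds its degree from above. By the usual arguments, stability is open, stable objects are simple, and stable limits are unique. We obtain a relative moduli space which is a separated algebraic space of finite type over $\Omega_\nu/\Gamma_\nu$.

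By GAGA, its pullback to $\Omega_\nu$ is the analytic moduli space of stable $\lambda$-bundles, and this does not involve $\nu$. These pullbacks therefore glue to a $\Gamma$-equivariant analytic family $\cM\to\Omega$. We write $\cM^\nu_\lambda$ for $\cM_\lambda$ with the algebraic structure given by $\nu$. For $\lambda=(1,\tau,\eta)$ we set
\[
M(\tau,\eta)=\cM_\lambda^{\nu_3},\qquad \MB(\tau,\eta)=\cM_\lambda^{-\nu_2}\quad(\operatorname{Im}\eta>0).
\]
The identity map of $\cM_\lambda$ is the Riemann--Hilbert correspondence. It exchanges a period with the step, as in \cite{Kr,Ra}.

\begin{prop}\label{bundle}
The map $\cM\to\Omega$ is a topological fiber bundle, and $\Omega$ is simply connected.
\end{prop}

\begin{proof}
The group $\SL_3(\R)$ acts transitively on $\Omega$. The stabilizer of $\lambda$ is $\C^*\ltimes U$, where $U=\Hom(\R^3/\ker\lambda,\ker\lambda)$. So $\Omega$ is homotopy equivalent to $\mathrm{SO}_3/\mathrm{SO}_2=S^2$.

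The group $U$ is the full expanding horospherical subgroup of the one-parameter group $\R_{>0}\subset\C^*$. The expanding translates of any $U$-orbit equidistribute in $\SL_3(\R)/\Gamma$ \cite[\S2.2]{KM}. Hence every orbit of the stabilizer in $\SL_3(\R)/\Gamma$ is dense. Equivalently, every $\Gamma$-orbit in $\Omega$ is dense.

The set of points of $\Omega$ near which $\cM$ is topologically trivial is open and $\Gamma$-invariant. It is nonempty, because a separated morphism of finite type is a fiber bundle over a dense open set \cite[Corollaire 5.1]{Ve}. (The proof, by compactification and Thom's isotopy lemma, applies to algebraic spaces.) So this set is all of $\Omega$.
\end{proof}

\subsection{Spectral correspondence}

\begin{definition}\label{generic}
A primitive vector $v\in\Z^3$ is \emph{generic} if the $a_i$ are distinct modulo $\Z^3+\R v$, and $\sum m_i'a_i\notin\Z^3+\R v$ for every $(r',m')$ satisfying \eqref{subtype}. The data \eqref{data} are \emph{generic} if $v_2$ and $v_3$ are generic. A \emph{Dolbeault datum} is a triple $(\lambda,v,\nu)$ in which $v$ is generic, $v$ spans $\ker\lambda$ positively, and $\nu(v)=1$.
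\end{definition}

Suppose that $l\ge3$, $\gcd(m_i)=1$ and some $|m_i|$ equals $r$. Then no $m'$ in \eqref{subtype} is proportional to $m$, so the generic configurations are dense among the solutions of $\sum m_ia_i=0$. In particular, generic data exist in every rank.

Fix a Dolbeault datum and a slice $s_0$ containing no $a_i$. Here $\eta=0$, so a $\lambda$-bundle is a bundle $V_{s_0}$ on $E$ with a meromorphic automorphism $\phi$, given by transport around the closed leaves. The points $z_i=\lambda(a_i)\in E$ are distinct. Let $u$ be the coordinate on $\PP^1$. Let $Y$ be the blow-up of $E\times\PP^1$ at $(z_i,0)$ for $m_i>0$ and at $(z_i,\infty)$ for $m_i<0$, with exceptional curves $\Xi_i$. Let $D$ be the strict transform of $E\times\{0,\infty\}$. It is smooth and anticanonical, and we take $\sigma_S=dz\wedge du/u$. Let $\pi:S\to E$ be the projection.

\begin{prop}[Spectral correspondence]\label{spectral}
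There is a line bundle $\mathcal L$ on $Y$ satisfying {\rm(G)} such that $\cM^\nu_\lambda\cong M$. The map $f$ records the characteristic polynomial of $\phi$.
\end{prop}

\begin{proof}
The map $\pi$ is affine. Near $z_i$, the surface $S$ has coordinates $u^{\pm1}$ and $w$ with $u^{\pm1}w=z-z_i$, where the sign is that of $m_i$. So a sheaf $F$ on $S$ which is finite and flat over $E$ is the same as a bundle $\pi_*F$ with a meromorphic automorphism $\phi=u$, invertible away from the $z_i$, such that $\phi^{\pm1}$ and $(z-z_i)\phi^{\mp1}$ are regular at $z_i$. This holds in families. Thus $\lambda$-bundles of type $(r,m)$ correspond to pure one-dimensional sheaves with compact support in $S$, of degree $r$ over $E$, with $c_1(F)\cdot\Xi_i=|m_i|$. These numbers and triviality on $D$ determine $\mathcal L=\det F$.

By \eqref{data} there is a rational function $g$ on $E$ with divisor $\sum m_iz_i$. The curve $u^r=g$ belongs to $B$, so $B\ne\emptyset$. By \eqref{degmod}, Lemma \ref{degree} and genericity, no $\lambda$-bundle of type $(r,m)$ has a nonzero proper subbundle. Applied to $\cO_C$, this shows that every $C\in B$ is integral. Such a curve dominates $E$, so $n\ge1$.

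If $c>1$ divided $c_1(\mathcal L)$, then $(r/c,m/c)$ would violate genericity. So (G) holds. By \eqref{slices}, the condition $d(V)=0$ prescribes $\chi(F)$, and the prescribed value is an integer by \eqref{data}. Stability is automatic.
\end{proof}

\section{Cohomology}

\subsection{The symplectic class}
In this subsection and the next, $(Y,D,\mathcal L)$ is any triple satisfying (G), and $\sH=H^*(M)$. By the Gysin sequence, the only Hodge types in $H^2(S)$ are $(1,1)$, $(2,1)$ and $(1,2)$. It follows that $\sigma_S\in I^{2,1}$ and $\bar\sigma_S\in I^{1,2}$. The support of $\FF$ in $M\times S$ is proper over $M$, so we have a morphism of mixed Hodge structures
\[
\mu:H^2(S,\Q)\to H^2(M,\Q),\qquad\mu(\xi)=\int_S\ch_2(\FF)\,\xi .
\]
Put $\sigma=\mu(\sigma_S)\in I^{2,1}$, so that $\bar\sigma\in I^{1,2}$. These classes do not change when $\FF$ is twisted by a line bundle from $M$ or from $S$.

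We use Deligne's isomorphisms $\Gr_F^pH^j(M)=H^{j-p}(\tX,\Omega^p(\log\partial))$, which respect products \cite{De}. In particular $\sigma$ is a logarithmic $2$-form. An operator on a graded commutative algebra has \emph{order $0$} if it is a multiplication operator. It has \emph{order at most $m$} if its graded commutators with multiplication operators have order at most $m-1$.

\begin{prop}\label{CHL}
\begin{enumerate}
\item We have $\Gr^0_FH^2(M)=0$.
\item Cup product with $\sigma$ and the grading $p-n$ extend to an $\fsl_2$-triple on $\sH$ whose lowering operator has order at most $2$. The same holds for $\bar\sigma$ and $q-n$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{basic}, $H^0(\Omega^2_{\tX})$ embeds in the space of symmetric $2$-forms on $Y^n$. This space vanishes because $H^0(K_Y)=0$ and $\wedge^2H^0(\Omega_Y^1)=0$. Hence $H^2(\cO_{\tX})=0$, which is (1).

On a dense open set $M_0\subset M$, the sheaf $\FF$ has a section. It gives an exact sequence
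\[
0\to\cO_{\mathcal C}\to\FF\to\FF\otimes\cO_{\mathcal Z}\to0,
\]
where $\mathcal C$ is the universal curve and $\mathcal Z=\{x_1,\dots,x_n\}$ is \'etale over $M_0$. So $\ch_2(\FF)=\ch_2(\cO_{\mathcal C})+[\mathcal Z]$. The contribution of the first term to $\sigma$ comes from $H^2(B)=0$. Thus $\sigma$ and $\sum x_i^*\sigma_S$ are logarithmic forms on $M_0$ with the same class, and so they are equal. By Lemma \ref{basic}, $\sigma^n\ne0$. By Theorem \ref{logsymp}, $\sigma^n$ is a section of a trivial line bundle on $\tX$. Hence $\sigma$ is everywhere nondegenerate as a logarithmic form.

Wedge product with $\sigma$, the grading $p-n$ and contraction with the inverse bivector now form an $\cO$-linear $\fsl_2$-triple on $\bigoplus_p\Omega^p(\log\partial)$. The contraction has order $2$. Pass to Dolbeault cohomology, and identify the algebra $\Gr_F\sH$ with $\sH$ by Deligne's bigrading. This proves (2) for $\sigma$.

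Complex conjugation on $\Gr^W\sH\cong\sH$ is an antilinear ring automorphism. It exchanges $p$ with $q$ and $\sigma$ with $\bar\sigma$, which gives the statement for $\bar\sigma$.
\end{proof}

\subsection{The action of $\fsl_4$}
We need two results on a flat projective family of integral locally planar curves of genus $n$ over a smooth base $B$, whose relative compactified Jacobian $f:M\to B$ has smooth total space.
\begin{itemize}
\item \emph{Full support} \cite{MY,MiS}. Let $R^1$ be the local system of first cohomology groups of the smooth curves. Then
\[
Rf_*\Q[\dim B]\cong\bigoplus_{k=0}^{2n}\mathrm{IC}(\wedge^kR^1)[-k].
\]
We index $P$ so that $P_k$ is the contribution of the summands with index at most $k$.
\item \emph{Multiplicative decomposition} \cite[Theorem 0.7]{MSY2}. If $M$ is holomorphic symplectic and $f$ is Lagrangian, this decomposition can be chosen compatibly with cup product. In particular, $P$ is split by a grading of the algebra $H^*(M,\Q)$.
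\end{itemize}
In our case $P_0H^2=H^2(B)=0$, and $P_1H^2$ is the kernel of restriction to a smooth fiber. The classes $\sigma$ and $\bar\sigma$ lie in this kernel because of their Hodge types. By \cite{Sa}, each $P_k$ is a mixed Hodge substructure.

Call $\omega\in I^{1,1}\subset H^2(M)$ a \emph{relative theta class} if it restricts to a nonzero multiple of the theta class on the smooth fibers. The determinant of cohomology in degree $n-1$ gives one. By full support and the hard Lefschetz theorem for Jacobians, $\omega^i:\Gr^P_{n-i}\sH\to\Gr^P_{n+i}\sH$ is an isomorphism.

We write $E_{ab}$, $0\le a,b\le3$, for the matrix units, and $\fsl_3\subset\fsl_4$ for the block with indices $1,2,3$.

\begin{theorem}\label{sl4}
Let $\omega$ be a relative theta class. There is an algebra grading $H^j(M)=\bigoplus H^j_{p,q,k}$ which refines Deligne's bigrading and in which $k$ splits $P$, and there is an action of $\fsl_4$ on $\sH$, with the following properties.
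\begin{enumerate}
\item $E_{10},E_{20},E_{30}$ act by cup product with $\sigma,\bar\sigma,\omega$.
\item $E_{11}-E_{00}$, $E_{22}-E_{00}$, $E_{33}-E_{00}$ act by $h_1=p-n$, $h_2=q-n$, $h_3=k-n$.
\item $\fsl_3$ acts by derivations which preserve the cohomological degree.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: the grading.} Let $G$ be the group of automorphisms of the graded algebra $\sH$ which preserve $P$ and act on each $\Gr_k^P$ by $c^k$, for some $c\in\C^*$. By the multiplicative decomposition, $G$ is an extension of $\C^*$ by a unipotent group. The torus $T$ of Deligne's bigrading normalizes $G$. A maximal torus of the connected solvable group $GT$ containing $T$ meets $G$ in a maximal torus of $G$. This gives a multiplicative splitting $k$ of $P$ which commutes with $p$ and $q$.

Let $x_1=\sigma$ and $x_2=\bar\sigma$, and let $x_3$ be the component of $\omega$ with $k=2$. Their degrees $(p,q,k)$ are $(2,1,1)$, $(1,2,1)$ and $(1,1,2)$. So the operators $L_a$ of multiplication by $x_a$ satisfy
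\[
[L_a,L_b]=0,\qquad[h_a,L_b]=(1+\delta_{ab})L_b .
\]
Each pair $(L_a,h_a)$ extends to an $\fsl_2$-triple $(L_a,h_a,\Lambda_a)$. By uniqueness, $\Lambda_a$ is homogeneous for all the gradings, of degree opposite to that of $L_a$. We first prove the theorem with $x_3$ in place of $\omega$.

\emph{Step 2: relations.} For $a\in\{1,2\}$ and $b,c\ne a$ we have
\begin{equation}\label{order2}
[[\Lambda_a,L_b],L_c]=0 .
\end{equation}
Indeed, by Proposition \ref{CHL}(2) the left side is multiplication by a class in $H^2(M)$. This class has $p=0$ if $a=1$, and $q=0$ if $a=2$. It vanishes by Proposition \ref{CHL}(1) and Hodge symmetry.

For the same $a$ and $b$, we have $(\ad L_b)^2\Lambda_a=0$, $(\ad L_b)^2\Lambda_b=-2L_b$ and $(\ad L_b)^3\Lambda_b=0$. Therefore
\[
(\ad L_b)^3[\Lambda_a,\Lambda_b]=-6\,[[L_b,\Lambda_a],L_b]=0 .
\]
The operator $[\Lambda_a,\Lambda_b]$ has $h_b$-weight $-3$, and $(\ad L_b)^3$ is injective in that weight. So the three operators $\Lambda_a$ commute.

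\emph{Step 3: Chevalley generators.} For the second triple, $L_3$ is a highest weight vector of weight $1$, and $\Lambda_3$ is a lowest weight vector of weight $-1$. Conjugate the third triple by the Weyl element of the second. We get a triple $(Y_3,h_3-h_2,X_3)$ with $Y_3=\pm[\Lambda_2,L_3]$ and $X_3=\pm[L_2,\Lambda_3]$. Put
\[
(X_1,Y_1)=(L_1,\Lambda_1),\qquad(X_2,Y_2)=(\Lambda_2,L_2).
\]
The brackets $[X_a,Y_a]$ are $h_1$, $-h_2$ and $h_2-h_3$. They act on the $X_b$ through the Cartan matrix of type $A_3$, and on the $Y_b$ through its negative.

We check that $[X_a,Y_b]=0$ for $a\ne b$. For $\{a,b\}=\{1,2\}$ this says $[L_1,L_2]=[\Lambda_1,\Lambda_2]=0$. For $\{a,b\}=\{2,3\}$ it holds because $L_3$ and $\Lambda_3$ generate two-dimensional representations of the second triple. The relation $[X_1,Y_3]=0$ is a case of \eqref{order2}. It shows that $Y_3$, like $h_3-h_2$, commutes with $L_1$ and $h_1$, hence with the whole first triple. Since $X_3$ is determined by $Y_3$ and $h_3-h_2$, it also commutes with the first triple. This gives $[X_3,Y_1]=0$.

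On a finite-dimensional space these relations imply the Serre relations. We obtain an action of $\fsl_4$ in which $X_1,X_2,X_3$ are $E_{10},E_{02},\pm E_{23}$. With the appropriate sign, $E_{30}$ acts as $L_3$. This proves (1) and (2) for $x_3$.

\emph{Step 4: derivations.} For $a\in\{1,2\}$ and $b\ne a$, the operator $[\Lambda_a,L_b]$ has order at most $1$, and it kills $1$ for degree reasons. So it is a derivation. The differences $h_a-h_b$ are derivations too. Together these operators span a parabolic subalgebra of $\fsl_3$, which therefore kills the cup product in $\Hom(\sH\otimes\sH,\sH)$. A vector in a finite-dimensional representation which is killed by a parabolic subalgebra is invariant. This proves (3). It also shows that $\Lambda_3$ has order at most $2$, being the commutator of $\Lambda_1$ with a derivation.

\emph{Step 5: from $x_3$ to $\omega$.} Since $P_0H^2=0$, the class $y=\omega-x_3$ has degree $(1,1,1)$. Let $L_y$ be multiplication by $y$, and put $\delta=[\Lambda_3,L_y]$. As in Step 4, $\delta$ is a derivation. It preserves $j$, $p$ and $q$, and it lowers $k$ by one. So it kills $\sigma$, $\bar\sigma$ and $y$. Also
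\[
\delta(x_3)=[\delta,L_3](1)=-[h_3,L_y](1)=-y .
\]
The algebra automorphism $\exp(-\delta)$ thus preserves $P$ and Deligne's bigrading, fixes $\sigma$ and $\bar\sigma$, and sends $x_3$ to $\omega$. Transporting the grading and the action by it completes the proof.
\end{proof}

\begin{cor}\label{symmetry}
The number $\dim H^j_{p,q,k}$ is symmetric in $p,q,k$. In particular $\dim\Gr^P_kH^j(M)=\dim\Gr^k_FH^j(M)$.
\end{cor}

\begin{proof}
The Weyl group of $\fsl_3$ preserves $j$ and permutes $h_1,h_2,h_3$.
\end{proof}

\begin{lem}\label{rigid}
An operator on $\sH$ which commutes with $\sigma$, $\bar\sigma$ and $\omega$, and which lowers $P$ or lowers $W$, is zero.
\end{lem}

\begin{proof}
Its homogeneous components are highest weight vectors for all three $\fsl_2$-triples. So their weights for $h_3$ and for $h_1+h_2$ are nonnegative.
\end{proof}

\subsection{Monodromy}
We return to difference equations with generic data \eqref{data}. By Proposition \ref{bundle}, the algebras $H^*(\cM_\lambda)$ are canonically identified with a single algebra $\sH$, on which $\Gamma$ acts. Every finite-dimensional representation of $\Gamma$ over $\Q$ agrees on a subgroup of finite index with an algebraic representation of $\SL_3$ \cite[Theorem 16.2]{BMS}. Let $\rho$ be the resulting representation of $\SL_3$, and of its Lie algebra, on $\sH$. By Zariski density, $\SL_3$ acts by algebra automorphisms.

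The direct images of $\Q$ on $\Omega_\nu/\Gamma_\nu$ underlie mixed Hodge modules (\cite{Sa}; see \cite{Tu} for algebraic spaces). They are local systems by Proposition \ref{bundle}. So they are graded polarizable variations of mixed Hodge structure with fibers $H^*(\cM^\nu_\lambda,\Q)$. In particular, the weight filtration of $\cM_\lambda^\nu$ is a filtration $W^\nu$ of $\sH$ which does not depend on $\lambda\in\Omega_\nu$.

A universal bundle $\mathcal V$ on $\cM\times\TT^\circ$ exists locally on $\cM$, uniquely up to a line bundle from $\cM$. Hence the normalized class
\[
\ch^\natural=\ch(\mathcal V)\exp\big(-c_1(\mathcal V|_{\cM\times\mathrm{pt}})/r\big)
\]
is globally defined and $\Gamma$-invariant. We get a map
\[
\kappa:(\C^3)^\vee\to\sH^2,\qquad\kappa(\ell)=\int_{\TT^\circ}\ch_2^\natural\wedge\alpha_\ell ,
\]
which is equivariant for $\Gamma$, hence for $\SL_3$. Since $d(V)=0$, on a fiber $\cM_\lambda$ it can be computed from any universal bundle without normalizing.

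We regard $\fsl_3$ as the traceless endomorphisms of $(\C^3)^\vee$. For a Dolbeault datum $(\lambda,v,\nu)$, put
\[
\fu_v=\{\ell\otimes v:\ell(v)=0\},\qquad\fu^\nu=\{\nu\otimes v':\nu(v')=0\}.
\]
These two subalgebras generate $\fsl_3$. We use the notation of Proposition \ref{spectral}.

\begin{lem}\label{kappa}
\begin{enumerate}
\item The class $\omega=\kappa(\nu)$ is a relative theta class.
\item The classes $\kappa(\lambda)$ and $\kappa(\bar\lambda)$ are nonzero multiples of $\sigma$ and $\bar\sigma$.
\item The operators in $\rho(\fu_v)$ lower $P$, and those in $\rho(\fu^\nu)$ lower $W^\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
As in \eqref{slices}, $\omega$ is the average over $s$ of $\int_E\ch_2(\mathcal V_s)$, which is the first Chern class of the determinant of cohomology of $\mathcal V_s$. So $\omega\in I^{1,1}$. Let $\FF$ be a universal spectral sheaf. Then $\mathcal V_s=\pi_*\FF(b_s)$, where $b_s$ is a combination of the $\Xi_i$. On a smooth fiber of $f$ we may normalize $\FF$ to be a Poincar\'e bundle which is trivial at one point of the curve. Each determinant of cohomology then has class minus theta. This proves (1).

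The Todd classes of $S$ and $E$ are trivial, and $H^4(S)=0$. So Grothendieck--Riemann--Roch gives
\begin{equation}\label{omega}
\omega=\int_S\big(\ch_3(\FF)+b\,\ch_2(\FF)\big),
\end{equation}
where $b\in H^2(S)$ is the average of the $b_s$.

Let $\ell\in N(\Z^3)^\vee$ satisfy $\ell(v)=0$. We view $\ell$ also as a real linear function of $z=\lambda$. The element $g_\ell:x\mapsto x+\ell(x)v$ of $\Gamma$ fixes $\lambda$, so $V\mapsto g_\ell^*V$ is an automorphism of $\cM_\lambda$. We compute it.

Lift $V$ to $\R^3$. Transport along the leaves identifies all slices with one meromorphic bundle on $\C$, on which $\Z^3\cap\ker\nu$ and $\phi$ act. Pulling back by $g_\ell$ replaces the slice $s=s_0$ by the graph $s=s_0+\ell(z)$. This multiplies the action of $\gamma\in\Z^3\cap\ker\nu$ by $\phi^{\ell(\gamma)}$. For each lift $a$ of a singular point, it replaces the lattice at $\lambda(a)$ by its image under $\phi^{-\ell(a)}$; note that $\ell(a)\in\Z$. Therefore the automorphism is $F\mapsto F\otimes\mathcal K_\ell$, where $\mathcal K_\ell$ is the following holomorphic line bundle on $S$. Its local sections are the meromorphic functions $\varphi$ on $S\times_E\C$ such that
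\[
\varphi(z+\lambda(\gamma),u)=u^{-\ell(\gamma)}\varphi(z,u),
\]
with $u^{\ell(a)}\varphi$ holomorphic over $\lambda(a)$, and $\varphi$ holomorphic elsewhere.

The operator $d+\ell(z)\,du/u$ is a connection on $\mathcal K_\ell$ away from the $\Xi_i$. In the frame $u^{-\ell(a)}$ its connection form is $\ell(z-\lambda(a))\,du/u$. This form is bounded, because $z-\lambda(a)=u^{\pm1}w$, and so its derivative has no residue along $\Xi_i$. Hence $c_1(\mathcal K_\ell)$ is represented by the locally integrable form $\frac{i}{2\pi}d\ell\wedge du/u$.

By \eqref{omega}, tensoring with $\mathcal K_\ell$ changes $\omega$ by $\mu(c_1(\mathcal K_\ell))$. By equivariance of $\kappa$, it changes $\omega$ by $-\kappa(\ell)$. Thus $\kappa(\ell)=c\,\mu(d\ell\wedge du/u)$ for a constant $c\neq0$. Both sides are linear in $\ell$, so we may take $\ell=\lambda$ or $\ell=\bar\lambda$. This proves (2).

The automorphism $F\mapsto F\otimes\mathcal K_\ell$ commutes with $f$ and is a translation on each smooth fiber. By full support it acts trivially on $\Gr^P\sH$. So $\rho(\fu_v)$ lowers $P$.

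The elements of $\Gamma$ which fix $\ker\nu$ pointwise form a lattice in $\exp\fu^\nu$. They give the monodromy along the elliptic curves that fiber $\Omega_\nu/\Gamma_\nu$. A polarizable integral variation of pure Hodge structure over an elliptic curve has finite monodromy \cite[4.2.8--4.2.9]{De}. Applying this to $\Gr^{W^\nu}\sH$ shows that $\rho(\fu^\nu)$ lowers $W^\nu$.
\end{proof}

Each Dolbeault datum now gives an action of $\fsl_4$ on $\sH$, by Theorem \ref{sl4} with $\omega=\kappa(\nu)$. For all of them, $E_{10},E_{20},E_{30}$ span the space $\mathfrak n$ of cup products with $\kappa((\C^3)^\vee)$. We identify $\fsl_3\subset\fsl_4$ with $\fsl((\C^3)^\vee)$ through its action on $\mathfrak n$.

\begin{prop}\label{levi}
For every Dolbeault datum, the action of $\fsl_3\subset\fsl_4$ is $\rho$.
\end{prop}

\begin{proof}
Call this action $\rho'$. For $x\in\fsl_3$, the operator $\rho(x)-\rho'(x)$ commutes with $\mathfrak n$. By Lemma \ref{kappa}(2), $\rho'(\fu_v)$ is spanned by $E_{13},E_{23}$, which lower $P$. Similarly $\rho'(\fu^\nu)$ is spanned by $E_{31},E_{32}$, which lower $W^\nu$. By Lemmas \ref{kappa}(3) and \ref{rigid}, the two actions agree on $\fu_v$ and $\fu^\nu$, and hence on $\fsl_3$.
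\end{proof}

\subsection{The $P=W$ identity}
For a Dolbeault datum, put $Z=h_1+h_2+h_3$ and $\st=2h_3-h_1-h_2$. The operator $Z$ commutes with $\rho$ and acts on $\mathfrak n$ with weight $4$. By Proposition \ref{levi}, $\st=\rho(3\nu\otimes v-1)$. By construction,
\begin{equation}\label{split}
n+\tfrac13(Z+\st)\ \text{ splits }P,\qquad 2n+\tfrac13(2Z-\st)\ \text{ splits }W^\nu .
\end{equation}

\begin{lem}\label{sameZ}
Two Dolbeault data with the same $(\lambda,v)$, or with the same $\nu$, have the same operator $Z$.
\end{lem}

\begin{proof}
Mark the objects attached to the second datum with a prime. The operator $Z-Z'$ commutes with $\mathfrak n$.

In the first case the two Hitchin maps agree as holomorphic maps, so $P=P'$. The difference of two operators splitting a filtration lowers that filtration. Also $\st-\st'\in\rho(\fu_v)$ lowers $P$. By \eqref{split}, $Z-Z'$ lowers $P$.

In the second case $\st-\st'\in\rho(\fu^\nu)$, and the same argument shows that $Z-Z'$ lowers $W^\nu$. In both cases Lemma \ref{rigid} gives $Z=Z'$.
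\end{proof}

The weight filtration of $\MB$ is $W=W^{-\nu_2}$. Let $\gamma\in\Gamma_{-\nu_2}$ send $v_1$ to $v_1+Nv_3$ and fix $v_2$ and $v_3$. It acts on $H_1(E_\eta)=\Z v_1\oplus\Z v_3$ as a power of the Dehn twist about the cycle of period $\eta$. It is the monodromy of the Betti family at the cusp $\eta\to0$. Let $\mathcal N$ be the logarithm of a unipotent power of $\gamma$ on $\sH$. It is a nonzero multiple of $\rho(\nu_1\otimes v_3)$.

By definition, $W^{\lim}$ is the monodromy filtration of $\mathcal N$ relative to $W$. This is the unique filtration with $\mathcal NW^{\lim}_i\subset W^{\lim}_{i-2}$ such that
\[
\mathcal N^i:\Gr^{W^{\lim}}_{w+i}\Gr^W_w\sH\longrightarrow\Gr^{W^{\lim}}_{w-i}\Gr^W_w\sH
\]
is an isomorphism for all $w$ and all $i\ge0$.

\begin{theorem}\label{PW}
For generic data \eqref{data} and every $\tau$, the perverse filtration of $\MD=M(\tau,0)$ satisfies
\[
P_k=W^{\lim}_{2k}=W^{\lim}_{2k+1}.
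\]
Moreover $\dim\Gr^P_kH^j(\MD)=\dim\Gr^k_FH^j(\MB)$.
\end{theorem}

\begin{proof}
Let $\lambda=(1,\tau,0)$, and choose $\lambda'$ whose kernel is spanned positively by $-v_2$. Apply Lemma \ref{sameZ} to consecutive terms of the sequence of Dolbeault data
\[
(\lambda,v_3,\nu_3),\quad(\lambda,v_3,\nu_3-\nu_2),\quad(\lambda',-v_2,\nu_3-\nu_2),\quad(\lambda',-v_2,-\nu_2).
\]
All four have the same operator $Z$. Put $\st_a=\rho(3\nu_a\otimes v_a-1)$, so that $\st_1+\st_2+\st_3=0$. By \eqref{split} for the first and last data,
\[
\mathsf k=n+\tfrac13(Z+\st_3)\ \text{ splits }P,\qquad\mathsf w=2n+\tfrac13(2Z-\st_2)\ \text{ splits }W .
\]

The operator $\mathcal N$ is the lowering element of an $\fsl_2$-triple in $\rho(\fsl_3)$ with neutral element $\mathsf y=\frac13(\st_3-\st_1)$. This triple commutes with $Z$ and $\st_2$, hence with $\mathsf w$. So the filtration split by $\mathsf w+\mathsf y$ has the defining properties of $W^{\lim}$. Finally,
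\[
\mathsf w+\mathsf y=2n+\tfrac13(2Z-\st_1-\st_2+\st_3)=2n+\tfrac23(Z+\st_3)=2\mathsf k .
\]
This proves the equality of the filtrations, both of which are defined over $\Q$.

The Hodge numbers of $\MB$ are constant on $\Omega_{-\nu_2}$, so we may compute them at $\lambda'$. By Corollary \ref{symmetry}, they equal the perverse numbers of the last datum. These are the multiplicities of the eigenvalues of $n+\frac13(Z+\st_2)$, which is conjugate to $\mathsf k$ under $\rho(\SL_3)$.
\end{proof}

\subsection{Generators}
Let $\mathsf R\subset H^*(\MD)$ be the subalgebra generated by the K\"unneth components of $\ch^\natural$. The pure part of $H^j$ is the sum of the $H^j_{p,q,k}$ with $p+q=j$. The monodromy carries Markman's theorem from this part to two others.

\begin{cor}\label{generators}
For generic data, the summand $H^j_{p,q,k}$ of $H^j(\MD)$ vanishes unless $\min(p+q,p+k,q+k)\ge j$. If equality holds, it is contained in $\mathsf R$.
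\end{cor}

\begin{proof}
The subalgebra $\mathsf R$ is stable under $\Gamma$, hence under $\rho$. By Proposition \ref{levi} and the action of the Weyl group, it suffices to consider $p+q$. The inequality holds because $\MD$ is smooth.

By Markman's diagonal argument (\cite[\S4]{Ma}, in the form of \cite[Proposition 3.3]{LL}), the pure part is generated by the components of $\int_S\ch(\FF)\xi$ for $\xi\in H^*(Y)$. The image of $H^*(Y)$ in $H^*(S)$ is spanned by $\pi^*H^*(E)$ and the $\Xi_i$. By Grothendieck--Riemann--Roch, the corresponding generators are K\"unneth components of $\ch(\mathcal V)$ along a slice and along small spheres around the $a_i$.

It remains to choose $\FF$ so that $x=c_1(\mathcal V|_{M\times\mathrm{pt}})/r$ lies in $\mathsf R$. Take a line bundle $\mathcal L'$ on $Y$ with $\chi(F\otimes\mathcal L')=1$. Normalize $\FF$ so that the determinant of cohomology of $\FF\otimes\mathcal L'$ is trivial. Its first Chern class is $x$ plus an element of $\mathsf R$, so $x\in\mathsf R$.
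\end{proof}

The proofs of Proposition \ref{resolution} and Theorem \ref{logsymp} do not use the integrality of the curves. That assumption enters through Lemma \ref{basic} and the two results quoted before Theorem \ref{sl4}. We expect that it can be dropped.

\begin{conj}
Theorem \ref{introsl4} holds for the locus of sheaves disjoint from $D$ in any fine projective moduli space of stable one-dimensional sheaves on $Y$.
\end{conj}

\appendix
\section{Proof of Proposition \ref{resolution}}\label{app}

Perfect complexes on a smooth projective variety form a locally geometric derived stack, whose tangent complex at $x$ is $\RHom(x,x)[1]$ \cite{TV}. The determinant is a morphism to the derived Picard stack, and its tangent map is the trace \cite{STV}. Let $\cP$ be the classical higher Artin stack of perfect complexes on $D$ with Tor-amplitude in $[-1,0]$, rank zero and trivial determinant. The last condition is imposed in the Picard scheme. The zero complex is an open point of $\cP$.

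\begin{lem}\label{smoothmap}
The morphism $X\to\cP$, $F\mapsto F|_D$, is smooth.
\end{lem}

\begin{proof}
A pure one-dimensional sheaf on $Y$ has projective dimension one, and $\mathcal L|_D$ is trivial, so the morphism is defined. Let $R'\to R$ be a small extension of Artinian local $\C$-algebras with kernel $J$. Let $F_R\in X(R)$ have closed fiber $F$, and let $x'\in\cP(R')$ lift $F_R|_D$.

Restriction of perfect complexes from $Y$ to $D$ has relative tangent complex $\RHom(F,F(-D))[1]$. So the obstruction to a lift of $F_R$ inducing $x'$ lies in $\Ext^2(F,F(-D))\otimes J$. Since $F$ is simple, the trace maps this space isomorphically to $H^2(\cO_Y(-D))\otimes J$. The trace of the obstruction is the obstruction to lifting $\det F_R$ compatibly with $\det x'$. The bundle $\mathcal L\otimes R'$ is such a lift, because $\det x'$ is trivial and units of $R$ lift to $R'$.

Hence $F_R$ lifts. The determinant of the lift is trivial on $D$, so it equals $\mathcal L\otimes R'$ by the injectivity of $H^1(\cO_Y)\to H^1(\cO_D)$.
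\end{proof}

Since $D$ is a smooth curve, every point of $\cP$ has the form $x=A_1[1]\oplus A_0$, where $A_0$ is a sheaf and $A_1$ is a vector bundle. A \emph{successor} of $x$ is the cone of a nonzero map $\delta:A_1\to A_0$. Its cohomology sheaves are $\ker\delta$ and $\operatorname{coker}\delta$.

\begin{lem}\label{bounded}
The complexes $F|_D$ for $F\in X$, together with all their iterated successors, form a bounded family $\mathfrak S$. Chains of successors in $\mathfrak S$ have bounded length.
\end{lem}

\begin{proof}
Kernels and cokernels of maps between members of a bounded family are bounded. Passing to a successor either lowers the total rank of $A_0$, or preserves it and lowers the length of the torsion of $A_0$. In a bounded family this length is bounded. So after a bounded number of steps every chain has ended or the rank has dropped. Conclude by induction on the rank.
\end{proof}

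Choose $\cO_D(1)$ so that, for all $x\in\mathfrak S$, the sheaves $A_0(1)$ and $A_1(1)$ are globally generated and have no $H^1$.

Let $U\to\cP$ be a smooth map from a scheme, given by a complex $\mathcal E$, and let $o\in U$ map to $x\in\mathfrak S$. The preimage $U^\circ$ of the zero complex is smooth. After shrinking $U$ around $o$, the complex $Rp_*\mathcal E(1)$ has Tor-amplitude in $[-1,0]$. Let $\widetilde U$ be the closure of $U^\circ$ in the blow-up of the product of the Fitting ideals of $R^0p_*\mathcal E(1)$. We prove the following statement.
\begin{itemize}
\item[$(*)$] Near each point over $o$, the scheme $\widetilde U$ is smooth and $\widetilde U\setminus U^\circ$ is a normal crossing divisor. If exactly one branch $s=0$ passes through the point, then nearby the pullback of $\mathcal E$ is a sheaf annihilated by $s$.
\end{itemize}
By Lemma \ref{smoothmap}, Proposition \ref{resolution} is the case $U=X$.

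The formation of $\widetilde U$ commutes with smooth base change. Any two pointed smooth charts at $x$ have a common smooth cover, namely a chart of their fiber product over $\cP$. So $(*)$ depends only on $x$. It is trivial for $x=0$. By Lemma \ref{bounded}, we may assume that $x=A_1[1]\oplus A_0$ is nonzero and that $(*)$ holds for all its successors.

\emph{A chart at $x$.} Take a smooth chart of the stack of pairs of sheaves on $D$ at $(A_1,A_0)$, with universal sheaves $\mathcal A_1,\mathcal A_0$. Shrink it so that $\mathcal A_1$ is locally free and the conditions on $\cO_D(1)$ hold on every fiber. Let $T$ be the closed subscheme where the two determinants agree, with base point $t_0$. Let $U\to T$ be the linear scheme of homomorphisms $\delta:\mathcal A_1\to\mathcal A_0$. Put $\mathcal E=\operatorname{Cone}(\delta)$ and $o=(t_0,0)$.

The cone morphism, from the derived stack of triples $(A_1,A_0,\delta)$ to that of perfect complexes, has relative tangent complex $\RHom(A_0,A_1)[1]$. It is smooth because $\Ext^2_D(A_0,A_1)=0$. Hence $U\to\cP$ is smooth.

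\emph{The first blow-up.} The sheaf $R^0p_*\mathcal E(1)$ is the cokernel of the map of vector bundles $p_*\mathcal A_1(1)\to p_*\mathcal A_0(1)$ induced by $\delta$. Its Fitting ideals are the ideals of minors of this matrix. By global generation, the entries cut out the zero section of $U$ as a scheme. We blow up this ideal first.

The blow-up of a linear scheme along its zero section is the total space of the tautological line bundle on its projectivization. It is covered by charts
\[
U_1\times\C\to U,\qquad(\delta,s)\mapsto s\delta ,
\]
where $U_1=\{y=1\}\subset U$ for a linear coordinate $y$. The subset $U_1\times\C^*$ is open in $U$, and on it $\operatorname{Cone}(s\delta)\cong\operatorname{Cone}(\delta)$. So $U_1\to\cP$ is smooth. The points of $U_1$ over $t_0$ map to successors of $x$.

\emph{The remaining blow-ups.} The $i\times i$ minors for $s\delta$ are $s^i$ times those for $\delta$, and the preimage of $U^\circ$ in the chart is $U_1^\circ\times\C^*$. Therefore $\widetilde U$ is covered by the schemes $\widetilde U_1\times\C$, with boundary
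\[
\big((\widetilde U_1\setminus U_1^\circ)\times\C\big)\cup\big(\widetilde U_1\times\{0\}\big).
\]
The points over $o$ have $s=0$ and lie over $t_0$. By induction, $\widetilde U$ is smooth with normal crossing boundary near each of them.

If only one branch passes through such a point, the point lies in $U_1^\circ\times\{0\}$. There $\delta$ is an isomorphism, so $\operatorname{Cone}(s\delta)\cong\mathcal A_0/s\mathcal A_0$. This proves $(*)$, and with it Proposition \ref{resolution}. \qed

\end{document}
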